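\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\htop}{h_{\operatorname{top}}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Haar Measure and the Entropy of Algebraic Actions]{Haar Measure and the Topological Entropy of Algebraic Actions of Sofic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a sofic group act by automorphisms on a compact group $X$, and suppose that the Haar measure has microstates. We prove that if $X$ is connected, then the entropy of the Haar measure equals the topological entropy. For abelian $X$ the difference is at most the entropy of the group of components. We then show that equality fails in general, which answers a question of Hayes. Every nonabelian free group has a mixing group shift of finite type whose Haar entropy, for a suitable sofic approximation, is nonnegative and strictly smaller than its topological entropy.
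\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the relation between two entropies of an action $G\actson X$ of a countable sofic group by automorphisms of a compact metrizable group. Once a sofic approximation $\sigma_i\colon G\to S_{d_i}$ is fixed, the work of Bowen \cite{Bow} and Kerr--Li \cite{KL} provides a topological entropy $\htop(X)$ and an entropy $h_{m_X}(X)$ of the Haar measure $m_X$. One always has $h_{m_X}(X)\le \htop(X)$. For amenable $G$ the two are equal, by a theorem of Deninger \cite{Den}, and Kerr--Li asked when this persists \cite[Problem 7.7]{KL}.

There is one evident obstruction. The topological entropy is nonnegative, while $m_X$ may have no microstates, and then its entropy is $-\infty$. Call $m_X$ \emph{sofic} if it has arbitrarily good microstates for all large $i$. If it is not sofic, equality fails along a subsequence of $(\sigma_i)_i$.

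Gaboriau--Seward \cite{GS} proved equality for profinite $X$ with dense homoclinic group. Hayes \cite[Theorem 1.1]{H16} proved it whenever $m_X$ is a local and doubly empirical limit of measures on the model spaces, in the sense of Austin \cite{Aus}. This condition, stronger than soficity, is now called \emph{strong soficity}. It was later deduced from soficity for special approximations. Alpeev \cite{Alp} treated the maximal approximations that he constructs. Hayes \cite{H18} treated ergodic actions and approximations with ergodic centralizer, such as those given by chains of normal subgroups. The introduction of \cite{H18} records as open the question whether the two entropies agree whenever the Haar entropy is not $-\infty$.

We show that soficity suffices for connected groups, and that the answer to the general question is no. As in \cite{H16}, the positive result is stated for entropy in the presence, which is recalled in Section \ref{S:micro}. We write $X^0$ for the identity component of $X$.

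\begin{thm}\label{T:positive}
Let $G$ be a countable group with a sofic approximation $(\sigma_i)_i$, acting by automorphisms on a compact metrizable group $X$. Suppose that $m_X$ is sofic. Let $Y$ be a closed, normal, $G$-invariant subgroup of $X$.
\begin{enumerate}[(i)]
\item If $X$ is connected, then $\htop(X/Y:X)=h_{m_X}(X/Y:X)$. In particular $\htop(X)=h_{m_X}(X)$.
\item If $X$ is abelian, then $\htop(X/Y:X)\le h_{m_X}(X/Y:X)+\htop(X/X^0:X)$.
\end{enumerate}
\end{thm}

Thus for connected $X$, the entropies agree along every subsequence if and only if $m_X$ is sofic. No ergodicity is assumed, and the approximation is arbitrary. Both parts come from Theorem \ref{T:relative}, which applies to all compact metrizable groups and contains \cite[Theorem 1.1]{H16}. Connectedness cannot be dropped from (i).

\begin{thm}\label{T:negative}
Let $G$ be a countable nonabelian free group and $p$ a prime. There are a finite $\F_p$-vector space $A$, a subshift of finite type $X\subseteq A^G$ which is a subgroup, and a sofic approximation of $G$ by homomorphisms, such that $G\actson(X,m_X)$ is mixing, $m_X$ is sofic, and
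\[0\le h_{m_X}(X)<\htop(X)<\infty.\]
If the rank of $G$ is large enough in terms of $p$, one can also arrange that $h_{m_X}(X)=0$.
\end{thm}

In the last case the bound of Theorem \ref{T:positive}(ii) is attained with a nonzero error term. By \cite{H16}, these actions are sofic but not strongly sofic. The construction has a second consequence.

\begin{cor}\label{C:luck}
For every prime $p$ there are a finitely generated free group $H$, a matrix $M$ over $\F_p[H]$, and two sofic approximations of $H$ by homomorphisms, such that $d_i^{-1}\dim\ker\sigma_i(M)$ tends to $0$ along the first and is bounded away from $0$ along the second. The associated group shift has zero topological entropy along the first and positive topological entropy along the second.
\end{cor}

So the sofic L\"uck approximation theorem, proved in characteristic zero by Jaikin-Zapirain \cite{J19}, has no analogue in positive characteristic (see \cite{Jsurvey} for the problem). Dependence on the approximation was raised for algebraic actions in \cite{GS}. For non-algebraic actions, two different positive entropies were found in \cite{ABL}.

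We now sketch the proofs. Theorem \ref{T:positive} rests on the convolution argument of Berg \cite{Berg} and Hayes \cite{H16}. The new point is that a single Haar microstate supplies, through its powers, enough randomness to convolve with.

For Theorem \ref{T:negative} we use an overdetermined system of linear equations and two approximations. The first is random with a planted solution, and has essentially no other solutions. This is a first moment computation of the kind behind Bowen's $f$-invariant \cite{Bf}; planted models are also used in \cite{ABL}. The second is algebraic and has exponentially many solutions. One further generator links the two, so that a Haar microstate is determined on the second part by its values on the first. Topological microstates are not so constrained.

The algebraic approximation comes from a Tanner code with Reed--Solomon local codes, whose rate is positive although counting constraints gives no bound. Such codes were sought in \cite{DLZ}. Positive rate beyond the counting bound was obtained by Kopparty--Tamo \cite{KT} with growing degree, and by Li \cite{Li} with bounded degree on coset complexes; see \cite[Section 1.4]{Li} for concurrent arithmetic constructions. We need locally tree-like examples, and give a self-contained construction. Its equations are Lang torsors, modeled on Drinfeld's shtukas and on the supersingular locus of a Hilbert modular surface. Modular varieties are also used for codes in \cite{Mae}. Our dimension count uses the contraction of degrees familiar from the Cartier operator.

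The paper is arranged as follows. Section \ref{S:micro} fixes notation and isolates the property needed for convolution. Section \ref{S:equality} proves Theorem \ref{T:positive}. Section \ref{S:codes} constructs the codes, and Section \ref{S:failure} proves Theorem \ref{T:negative} and Corollary \ref{C:luck}. The last two sections do not depend on Section \ref{S:equality}.

\section{Microstates and Scattering Subgroups}\label{S:micro}

Let $G\actson X$ be an action by automorphisms, and let $\sigma_i\colon G\to S_{d_i}$ be a sofic approximation with $d_i\to\infty$. For a continuous dynamically generating pseudometric $\rho$ on $X$, put $\rho_2(\phi,\psi)^2=d^{-1}\sum_j\rho(\phi(j),\psi(j))^2$ on $X^d$. For finite $F\subseteq G$ and $\delta>0$, let
\[\Map(F,\delta,\sigma_i)=\{\phi\in X^{d_i}:\rho_2(g\phi,\phi\circ\sigma_i(g))<\delta\text{ for all }g\in F\}.\]
For finite $L\subseteq C(X)$, let $\Map_{m_X}(F,L,\delta,\sigma_i)$ consist of those $\phi\in\Map(F,\delta,\sigma_i)$ with $|d_i^{-1}\sum_jf(\phi(j))-\int f\,dm_X|<\delta$ for all $f\in L$.

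If $Y$ is a closed normal invariant subgroup, write $N_\eps^{X/Y}(\Omega)$ for the largest size of a subset of $\Omega\subseteq X^{d}$ which is $\eps$-separated in $(X/Y)^d$. Then
\[\htop(X/Y:X)=\sup_{\eps>0}\ \inf_{F,\delta}\ \limsup_{i\to\infty}\frac1{d_i}\log N_\eps^{X/Y}(\Map(F,\delta,\sigma_i)),\]
and $h_{m_X}(X/Y:X)$ is defined in the same way from $\Map_{m_X}(F,L,\delta,\sigma_i)$. These numbers do not depend on the pseudometrics, and $Y=\{1\}$ gives the usual entropies; see \cite{KL,H16}. A \emph{Haar sequence} is a sequence $\phi_i\in X^{d_i}$ which eventually lies in every $\Map_{m_X}(F,L,\delta,\sigma_i)$. The measure $m_X$ is \emph{sofic} if a Haar sequence exists.

Until the end of Section \ref{S:equality}, $X$ and its quotients carry compatible bi-invariant metrics. Then $\Map(F,\delta,\sigma_i)$ is closed under pointwise inversion, and
\begin{equation}\label{E:product}
\Map(F,\delta,\sigma_i)\Map(F,\delta',\sigma_i)\subseteq\Map(F,\delta+\delta',\sigma_i).
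\end{equation}
For a finite-dimensional unitary representation $\pi$ of $X$, an element $\phi\in X^d$, and a random element $\theta$ of $X^d$, set
\[\widehat\phi(\pi)=\frac1d\sum_j\pi(\phi(j)),\qquad D_\pi(\theta)=\frac1{d^2}\sum_{j,l}\Big\|\E\big[\pi(\theta(j))\otimes\overline{\pi(\theta(l))}\big]\Big\|.\]
The norm is the operator norm. If $\theta,\theta'$ are independent, the expectations multiply, so
\begin{equation}\label{E:min}
D_\pi(\theta\theta')\le\min\{D_\pi(\theta),D_\pi(\theta')\}.
\end{equation}
We have $\tr(UV^*)=\ip{(U\otimes\overline V)\iota,\iota}$, where $\iota=\sum_a e_a\otimes e_a$. Hence, for every fixed $\psi\in X^d$,
\begin{equation}\label{E:variance}
\E\big\|\widehat{\psi\theta}(\pi)\big\|_{HS}^2\le(\dim\pi)D_\pi(\theta).
\end{equation}

\begin{defn}
Let $N$ be a closed normal invariant subgroup of $X$. We say that $N$ \emph{scatters} $\pi$ if, for all $F,\delta$, all $\eta>0$ and all large $i$, there is a random element $\theta$ of $N^{d_i}\cap\Map(F,\delta,\sigma_i)$ with $D_\pi(\theta)<\eta$. We call $N$ \emph{scattering} if it scatters every irreducible representation of $X$ which is nontrivial on $N$.
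\end{defn}

We use only the following facts about strong soficity. If $m_N$ is strongly sofic, there are random $\theta_i\in N^{d_i}$ which lie in each $\Map(F,\delta,\sigma_i)$ with probability tending to one, and such that for an independent copy $\theta_i'$ the empirical measure of $(\theta_i,\theta_i')$ tends to $m_N\otimes m_N$ in probability. Moreover, measure-theoretic factors of Bernoulli shifts are strongly sofic \cite[Lemma 5.11, Corollary 5.18]{Aus}; see also \cite[Section 2]{H16}.

\begin{lem}\label{L:strong}
If $m_N$ is strongly sofic, then $N$ is scattering.
\end{lem}

\begin{proof}
Let $\pi$ be irreducible and nontrivial on $N$. Since $N$ is normal, its fixed vectors form a subrepresentation, so $\int_N\pi\,dm_N=0$. Bound the operator norm by the Hilbert--Schmidt norm and apply Cauchy--Schwarz. This gives
\[D_\pi(\theta_i)^2\le\E\Big|\frac1{d_i}\sum_j\tr\pi\big(\theta_i(j)\theta_i'(j)^{-1}\big)\Big|^2\longrightarrow\Big|\int_N\tr\pi\,dm_N\Big|^2=0.\]
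Conditioning $\theta_i$ on $\Map(F,\delta,\sigma_i)$ changes $D_\pi$ by $o(1)$.
\end{proof}

\section{Equality of the Entropies for Connected Groups}\label{S:equality}

We begin with the convolution argument. By Lemma \ref{L:strong}, the case $N=X$ recovers \cite[Theorem 1.1]{H16}.

\begin{thm}\label{T:relative}
Suppose that $m_X$ is sofic and that $N$ is scattering. Then for every closed normal invariant subgroup $Y$,
\[\htop(X/Y:X)\le h_{m_X}(X/Y:X)+\htop(X/N:X).\]
\end{thm}

\begin{proof}
Soficity gives $h_{m_X}(X/Y:X)\ge0$, so we may assume that $h=\htop(X/N:X)$ is finite. Fix $\eps,\gamma,\delta>0$ and finite sets $F,L$. By the Peter--Weyl theorem there are $\eta>0$ and a finite set $\Pi$ of nontrivial irreducible representations with the following property. If $\phi\in\Map(F,\delta,\sigma_i)$ and $\|\widehat\phi(\pi)\|_{HS}<\eta$ for all $\pi\in\Pi$, then $\phi\in\Map_{m_X}(F,L,\delta,\sigma_i)$.

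Let $\Pi_0$ be the set of $\pi\in\Pi$ which are trivial on $N$. Choose $\eps'>0$ so that $\|\widehat\phi(\pi)-\widehat\psi(\pi)\|_{HS}<\eta/2$ for $\pi\in\Pi_0$ whenever $\phi,\psi$ are within $\eps'$ in $(X/N)^{d_i}$. Then choose $F'\supseteq F$ and $\delta'\le\delta/4$ so that, for large $i$, the set $\Map(F',\delta',\sigma_i)$ is covered by $e^{(h+\gamma)d_i}$ sets of diameter at most $\eps'$ in $(X/N)^{d_i}$. One of these contains a subset $\Omega$ of $\Map(F',\delta',\sigma_i)$ which is $\eps$-separated in $(X/Y)^{d_i}$ and satisfies
\[|\Omega|\ge e^{-(h+\gamma)d_i}N_\eps^{X/Y}(\Map(F',\delta',\sigma_i)).\]
Fix $\psi_0\in\Omega$. For large $i$ there is $\phi\in\Map(F,\delta/4,\sigma_i)$ with $\|\widehat\phi(\pi)\|_{HS}<\eta/2$ for all $\pi\in\Pi$.

Multiply independent scatterers, one for each $\pi\in\Pi\setminus\Pi_0$. By \eqref{E:product} and \eqref{E:min} we obtain a random $\theta\in N^{d_i}\cap\Map(F,\delta/4,\sigma_i)$ with $\sum_{\pi\in\Pi\setminus\Pi_0}(\dim\pi)D_\pi(\theta)\le\eta^2/2$. For $\psi\in\Omega$ put
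\[\psi^\theta=\phi\,\psi_0^{-1}\psi\,\theta\in\Map(F,\delta,\sigma_i).\]
Modulo $N$ this is within $\eps'$ of $\phi$, so its Fourier coefficients at $\Pi_0$ have norm less than $\eta$. By \eqref{E:variance} and Markov's inequality, the same holds at $\Pi\setminus\Pi_0$ with probability at least $1/2$. Hence, for some value of $\theta$, at least half of the maps $\psi^\theta$ lie in $\Map_{m_X}(F,L,\delta,\sigma_i)$. By bi-invariance they are $\eps$-separated in $(X/Y)^{d_i}$. Take logarithms, let $i\to\infty$, and optimize over the parameters.
\end{proof}

We next produce scattering subgroups from a Haar sequence. Let $\cZ$ be the center of $X$ and $\cZ_0$ its identity component.

\begin{lem}\label{L:torus}
If $X$ is abelian or connected and $m_X$ is sofic, then $\cZ_0$ is scattering.
\end{lem}

\begin{proof}
Every character $\lambda$ of $\cZ_0$ has a positive power which extends to $X$: take the determinant of an irreducible representation of $X$ lying over $\lambda$. Also, every character of $X$ which is trivial on $\cZ_0$ has finite order. Indeed, $X/\cZ_0$ is profinite if $X$ is abelian, and $X=\cZ_0[X,X]$ if $X$ is connected.

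Let $\pi$ be irreducible, acting on $\cZ_0$ by a character $\chi\ne1$, and fix $F,\delta,\eta$. Choose $c>0$ and a finite set $\Lambda_0\ni\chi$ of characters of $\cZ_0$ such that $\max_{\lambda\in\Lambda_0}|\lambda(z)-\lambda(z')|<c$ implies $\rho(z,z')<\delta/2$. Let $\Lambda$ be generated by $\Lambda_0$ and the characters $\lambda\circ g$ with $\lambda\in\Lambda_0$, $g\in F$. It is free abelian, because $\cZ_0$ is connected. So there are $n\ge1$ and a homomorphism $\tau\colon\Lambda\to\Hom(X,\T)$ with $\tau(\lambda)|_{\cZ_0}=\lambda^n$. For $\lambda\in\Lambda_0$ and $g\in F$, the characters $\tau(\lambda\circ g)$ and $\tau(\lambda)\circ g$ agree on $\cZ_0$. After replacing $\tau$ by a power, they are equal.

By duality, for each $x\in X$ there is $w(x)\in\cZ_0$ with $\lambda(w(x))=\tau(\lambda)(x)$ for all $\lambda\in\Lambda$. Let $(\phi_i)$ be a Haar sequence, and put $\theta_i(j)=w(\phi_i(j))^k$ with $k$ uniform in $\{1,\dots,K\}$. For $\lambda\in\Lambda_0$ and $g\in F$,
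\[\lambda(g\theta_i(j))=\tau(\lambda)(g\phi_i(j))^k,\qquad\lambda\big(\theta_i(\sigma_i(g)j)\big)=\tau(\lambda)\big(\phi_i(\sigma_i(g)j)\big)^k.\]
So for fixed $K$ and large $i$ we have $\theta_i\in\Map(F,\delta,\sigma_i)$. The character $\tau(\chi)$ has infinite order, so it pushes $m_X$ to the Haar measure of $\T$. Therefore
\[D_\pi(\theta_i)\longrightarrow\int_\T\Big|\frac1K\sum_{k=1}^Kz^k\Big|\,dz\le K^{-1/2}.\qedhere\]
\end{proof}

For the next two lemmas $X$ is connected, and we use its structure theory \cite[Theorems 9.19, 9.24]{HM}. There are countably many simple, simply connected compact Lie groups $K_b$, $b\in I$, with centers $Z_b$, and a homomorphism $\varpi\colon\prod_bK_b\to X$ with central kernel, such that
\[X=\cZ_0\,\varpi\Big(\prod_bK_b\Big),\qquad\cZ=\cZ_0\,\varpi\Big(\prod_bZ_b\Big),\qquad X/\cZ=\prod_bK_b/Z_b.\]
The group $G$ permutes the factors of $X/\cZ$. Its action lifts to $\prod_bK_b$, making $\varpi$ equivariant.

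\begin{lem}\label{L:center}
If $X$ is connected and $m_X$ is sofic, then $\cZ$ is scattering.
\end{lem}

\begin{proof}
Let $\pi$ have central character $\chi\ne1$. By Lemma \ref{L:torus} we may assume that $\chi$ is trivial on $\cZ_0$. The set $I_0$ of those $b$ for which $\chi_b=\chi\circ\varpi|_{Z_b}$ is nontrivial is then finite and nonempty.

Let $f_b$ be the real part of the sum of the fundamental characters of $K_b$. It is preserved by isomorphisms, and it attains its maximum only at $1$. For $y\in K_b$, let $r_b(y)$ be the element $z\in Z_b$ maximizing $f_b(z^{-1}y)$ if this is unique, and let $r_b(y)=1$ otherwise. The ties form a closed conjugation-invariant set. It meets each maximal torus $T$ in a null set, since for $z\ne z'$ the analytic function $f_b(z^{-1}y)-f_b(z'^{-1}y)$ on $T$ is nonzero at $y=z$. Away from ties, $r_b$ is locally constant and $r_b(zy)=zr_b(y)$ for $z\in Z_b$. Hence $\int_T\chi_b\circ r_b=0$ for $b\in I_0$.

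For $x\in X$, let $y_b(x)\in K_b$ be the $|Z_b|$-th power of any lift of the $b$-th coordinate of $x\cZ$. This is well defined and continuous in $x$. Set
\[w_k(x)=\varpi\Big(\big(r_b(y_b(x)^k)\big)_{b\in I}\Big)\in\cZ\qquad(k\ge1).\]
Each $w_k$ is equivariant. By Weyl's integration formula it is continuous at almost every point. The same formula shows that, for almost every $(x,x')$, the tuple $(y_b(x),y_b(x'))_{b\in I_0}$ generates a dense subgroup of a maximal torus of $\prod_{b\in I_0}K_b^2$. By equidistribution of its powers and dominated convergence,
\[\Delta_K=\iint\Big|\frac1K\sum_{k=1}^K\chi(w_k(x))\overline{\chi(w_k(x'))}\Big|\,dm_X(x)\,dm_X(x')\longrightarrow0\qquad(K\to\infty).\]

Let $(\phi_i)$ be a Haar sequence, and put $\theta_i=w_k\circ\phi_i$ with $k$ uniform in $\{1,\dots,K\}$. The empirical measure of $(\phi_i,\phi_i\circ\sigma_i(g))$ tends to the law of $(x,gx)$. Since $w_k$ is equivariant and almost everywhere continuous, $\theta_i$ eventually lies in any given $\Map(F,\delta,\sigma_i)$. Almost everywhere continuity also gives $D_\pi(\theta_i)\to\Delta_K$.
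\end{proof}

Let $I_{f}$ be the set of $b\in I$ with finite stabilizer in $G$. Put $P=\varpi(\prod_{b\in I_f}K_b)$ and $N=\cZ P$.

\begin{lem}\label{L:semisimple}
The subgroup $P$ is scattering, and $\htop(X/N:X)=0$.
\end{lem}

\begin{proof}
Let $b\in I_f$ have stabilizer $H$. The product of the factors in the orbit of $b$ is coinduced from $H\actson K_b$. The action of the finite group $H$ on $[0,1]^H$ is essentially free and nonatomic, so it factors onto $H\actson K_b$. Coinducing, and taking the product over all orbits in $I_f$, we see that $(P,m_P)$ is a factor of a Bernoulli shift. Lemma \ref{L:strong} now applies.

We have $X/N=\prod_{b\notin I_f}K_b/Z_b$, and finitely many coordinates determine its metric up to any given error. So it suffices to consider one coordinate $b\notin I_f$. Its stabilizer $H$ is infinite and acts isometrically on $K_b/Z_b$, for the Killing metric scaled to have diameter one.

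Let $0<\gamma<\eps^2$, and let $F\subseteq H$ be a sufficiently large finite set. For large $i$, a random choice gives $J\subseteq\{1,\dots,d_i\}$ with $|J|\le\gamma d_i$ such that $\sigma_i(F)J$ misses at most $\gamma d_i$ points. If $\delta$ is small and $\psi\in\Map(F,\delta,\sigma_i)$, then $\psi(\sigma_i(g)j)_b$ is within $\eps$ of $g\psi(j)_b$ for all but $\gamma d_i$ pairs $(g,j)$ with $g\in F$. So if two such microstates have $b$-th coordinates within $\eps$ on $J$, these coordinates are within $3\eps$ outside a set of size $3\gamma d_i$. Consequently the $b$-th coordinates of all microstates are covered by $C_\eps^{\gamma d_i}$ sets of diameter at most $4\eps$, where $C_\eps$ does not depend on $\gamma$. Let $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:positive}]
If $X$ is connected, then $N=\cZ P$ is scattering by Lemmas \ref{L:center} and \ref{L:semisimple}, and $\htop(X/N:X)=0$. Theorem \ref{T:relative} gives one inequality in (i), and the other is trivial. If $X$ is abelian, apply Theorem \ref{T:relative} to $X^0=\cZ_0$, using Lemma \ref{L:torus}.
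\end{proof}

\section{Functions of Low Degree on Covers of the Plane}\label{S:codes}

From now on fix a prime $p$ and a power $r\ge23$ of $p$. Put
\[q=r^2,\qquad k=7r+3,\qquad\text{so that }3k<q.\]
Vectors are rows, and $v^{(r)}$ denotes the coordinatewise $r$-th power of $v$.

\begin{thm}\label{T:code}
Let $N_1,N_2\in M_n(\F_p)$ have square zero, and put $u_1(c)=1+cN_1$ and $u_2(c)=1+cN_2$. Let $\mathcal C$ be the space of functions $f\colon\F_q^2\times\F_q^n\to\F_q$ such that, for all $a,b\in\F_q$ and $\xi\in\F_q^n$, both
\[x\mapsto f(x,b,\xi u_1(x))\qquad\text{and}\qquad y\mapsto f(a,y,\xi u_2(y^r))\]
are given by polynomials of degree less than $k$. Then $\dim_{\F_q}\mathcal C\ge q^{n+1}/2$.
\end{thm}

\begin{proof}
Let $B$ be the quotient of $\F_q[x,y,v_1,\dots,v_n,w_1,\dots,w_n]$ by the relations
\begin{equation}\label{E:cover}
w^{(r)}=v\,u_1(x^q-x),\qquad v^{(r)}=w\,u_2(y^q-y).
\end{equation}
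The monomials in $v,w$ with all exponents less than $r$ form a basis of $B$ over $\F_q[x,y]$. So $B$ is free of rank $r^{2n}=q^n$. It is \'etale over $\F_q[x,y]$, because the Jacobian of \eqref{E:cover} in $v,w$ is invertible.

Let $K\supseteq\F_q$ be a complete, algebraically closed, nonarchimedean field, and fix $R>1$ in its value group. Let $\mathcal S$ be the set of solutions of \eqref{E:cover} in $K$ with $|x|,|y|\le R$. Put $\lambda=R^{q/(r-1)}$. By \eqref{E:cover}, all coordinates of $v$ and $w$ are bounded by $\lambda$ on $\mathcal S$. Define
\[\deg f=\log_R\sup_{\mathcal S}|f|,\qquad B_d=\{f\in B:\deg f\le d\}.\]
Each $B_d$ is an $\F_q$-subspace. On $\F_q[x,y]$, the function $\deg$ is the total degree.

\emph{Part 1: every point of $\mathcal S$ lies in an analytic disc of radius $\varrho=R^{-3r}$.}
Fix $P=(x_0,y_0,v_0,w_0)\in\mathcal S$. Let $\mathcal T$ be the algebra of power series in $h,h'$ over $K$ which converge for $|h|,|h'|\le\varrho$, with the Gauss norm. Put $x=x_0+h$ and $y=y_0+h'$. The vectors $v=v_0+\dot v$ and $w=w_0+\dot w$ solve \eqref{E:cover} exactly when
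\[\dot v=-(h^q-h)v_0N_1+\dot w^{(r)}u_1(x-x^q),\qquad\dot w=-(h'^q-h')w_0N_2+\dot v^{(r)}u_2(y-y^q).\]
Consider pairs $(\dot v,\dot w)$ with zero constant term and norm at most $\varrho\lambda$. The first terms on the right have norm at most $\varrho\lambda$, and the two matrices have norm at most $R^q=\lambda^{r-1}$. So the right-hand sides map this set to itself, with Lipschitz constant at most $(\varrho\lambda^2)^{r-1}$. This is less than one, since $2q/(r-1)<3r$.

The fixed point defines a homomorphism $B\to\mathcal T$, $f\mapsto f_P$, with $f_P(0,0)=f(P)$. Every specialization with $|h|,|h'|\le\varrho$ is a point of $\mathcal S$. Hence the Gauss norm of $f_P$ is at most $R^{\deg f}$, and the coefficient $c_{ab}$ of $h^ah'^b$ in $f_P$ satisfies
\begin{equation}\label{E:cauchy}
|c_{ab}|\le R^{\deg f+3r(a+b)}.
\end{equation}

\emph{Part 2: $\dim B_{k-1}\ge q^{n+1}/2$.}
By \eqref{E:cover}, the ring $B$ is generated by $x$, $y$ and $r$-th powers. So each $f\in B$ can be written as
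\[f=\sum_{0\le a,b<r}x^ay^bf_{ab}^{\,r},\qquad f_{ab}\in B.\]
Expand at $P\in\mathcal S$ and reduce modulo $(h^r,h'^r)$. This gives the polynomial identity
\[\sum_{a,b<r}f_{ab}(P)^r\,x^ay^b=\sum_{a,b<r}c_{ab}\,(x-x_0)^a(y-y_0)^b.\]
Put $d_0=6r+2$. Comparing coefficients and using \eqref{E:cauchy}, we get
\[r\deg f_{ab}\le\deg f+(3r+1)(2r-2)=\deg f+(r-1)d_0.\]
Thus $f\in B_{d_0+rd}$ implies that every $f_{ab}$ lies in $B_{d_0+d}$. Since the $r^2$ elements $f_{ab}$ determine $f$,
\[\dim B_{d_0+rd}\le r^2\dim B_{d_0+d}.\]
Let $c$ bound the degrees of a basis of $B$ over $\F_q[x,y]$. Then $\dim B_d\ge q^n(d-c)^2/2$ for $d\ge c$. Therefore
\[\dim B_{d_0+r}\ge\limsup_{e\to\infty}r^{-2e}\dim B_{d_0+r^{e+1}}\ge q^nr^2/2.\]
Finally, $d_0+r=k-1$.

\emph{Part 3: $B_{k-1}$ embeds in $\mathcal C$.}
For $a,b\in\F_q$ and $\xi\in\F_q^n$, the curves
\[x\mapsto\big(x,b,\xi u_1(x),\xi^{(r)}u_1(x^r)\big),\qquad y\mapsto\big(a,y,\xi u_2(y^r),\xi^{(r)}u_2(y)\big)\]
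satisfy \eqref{E:cover}. An element $f\in B_{k-1}$ restricts on each of them to a polynomial over $\F_q$ which is bounded by $R^{k-1}$ on the disc of radius $R$. This polynomial has degree less than $k$. So the function $(a,b,v)\mapsto f(a,b,v,v^{(r)})$ belongs to $\mathcal C$.

Suppose that this function vanishes. As $k\le q$, the element $f$ vanishes identically on each curve of the first kind. For fixed $b$, these $q^n$ disjoint curves exhaust the solutions with $y=b$. The algebra $B/(y-b)$ is reduced, so $f\in(y-b)B$. Since $B$ is free, $f\in(y^q-y)B$.

It follows that the $j$-th coefficient of the characteristic polynomial of $f$ over $\F_q[x,y]$ is divisible by $(y^q-y)^j$. Up to sign, this coefficient is the $j$-th elementary symmetric function of the values of $f$ on a fiber, so its degree is at most $j(k-1)<jq$. Hence it is zero for every $j\ge1$. Thus $f$ is nilpotent, and $f=0$ because $B$ is reduced.
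\end{proof}

\section{Failure of Equality for Group Shifts}\label{S:failure}

We first define the shift. Consider the bipartite graph whose vertices are the \emph{points} $w\in\F_q^2$ and the \emph{lines} $\ell\in\{1,2,3\}\times\F_q$. The point $w=(a,b)$ has three edges $(w,1),(w,2),(w,3)$. They lead to the lines $(1,b),(2,a),(3,b)$ and carry the parameters $c_e=a,b,a$, respectively. The $q$ edges at a line carry each parameter once. Let $E$ be the set of edges, $E_3$ the set of edges $(w,3)$, and $E_{12}=E\setminus E_3$.

For a point $w$ and a line $\ell$, put
\[A_w=\{y\in\F_q^3:y_1+y_2+y_3=0\},\qquad A_\ell=\{f\in\F_q[x]:\deg f<k\}.\]
Let $A=\prod_vA_v$, the product being over all vertices. For the edge $e=(w,j)$ leading to $\ell$, define $\kappa_e,\kappa'_e\colon A\to\F_q$ by
\[\kappa_e(\alpha)=(\alpha_w)_j,\qquad\kappa_e'(\alpha)=\alpha_\ell(c_e).\]
Under the uniform measure on $A$, these $2|E|$ maps are uniformly distributed and pairwise independent.

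Let $\Gamma$ be the free group on $E\cup\{t\}$, and let $\kappa_t=\kappa'_t=0$. For $S\subseteq E\cup\{t\}$ define
\[X_S=\{x\in A^{\ip S}:\kappa_s(x(g))=\kappa'_s(x(gs))\text{ for all }g\in\ip S,\ s\in S\},\]
with the shift action $(gx)(h)=x(g^{-1}h)$. Write $X_\Gamma$ for $X_{E\cup\{t\}}$.

All admissible patterns on a finite subtree of the Cayley tree extend to a neighboring vertex in the same positive number of ways. Hence the Haar measure of $X_S$ is the Markov chain in which $x(1)$ is uniform, and each further value is uniform subject to the constraint on the edge leading to it. By pairwise independence, the values at two vertices at distance two are independent. By the Markov property, so are the restrictions to any two subtrees at distance at least two.

It is convenient to use right actions, $zg=\sigma(g)^{-1}z$. A \emph{labeling} of a finite $\ip S$-set $Z$ is a map $\omega\colon Z\to A$. It is \emph{exact} if $\kappa_s\omega(z)=\kappa_s'\omega(zs)$ for all $z\in Z$ and $s\in S$. The \emph{name} of $z$ is the function $g\mapsto\omega(zg)$. For an exact labeling, the names form an equivariant map $Z\to X_S$.

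An \emph{$S$-model} is a sequence of finite $\ip S$-sets $Z_i$ with exact labelings $\omega_i$, such that $|Z_i|\to\infty$, the actions are asymptotically free, and the distribution of the names tends to $m_{X_S}$.

\begin{lem}\label{L:extend}
Let $S\subseteq S'$, and let $(Z_i,\omega_i)$ be an $S$-model. Suppose that $Z_i$ is partitioned into a fixed number of cells, each occupying a proportion bounded away from zero. Assume that on each cell the distribution of names tends to $m_{X_S}$, and that $\kappa_s\omega_i$ and $\kappa'_s\omega_i$ have the same distribution for each $s\in S'\setminus S$.

Let the elements of $S'\setminus S$ act by independent random permutations, uniform subject to preserving every cell and keeping $\omega_i$ exact. Then asymptotic freeness, and convergence of the distribution of names to $m_{X_{S'}}$, hold in probability. In particular, some choice is an $S'$-model.
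\end{lem}

\begin{proof}
Fix a ball about $1$ in the Cayley tree of $\ip{S'}$. Deleting the edges labeled by $S'\setminus S$ cuts it into pieces, each contained in a coset of $\ip S$. Choose $z\in Z_i$ uniformly and find the points $zg$ piece by piece, revealing values of the random permutations only as they are needed.

When we cross a new $s$-edge from a point $z'$, we arrive at a uniformly random unused point of a certain class. This class consists of the points in the cell of $z'$ at which $\kappa'_s\omega_i$ equals $\kappa_s\omega_i(z')$. Crossing by $s^{-1}$ is symmetric. Each class has size at least a fixed multiple of $|Z_i|$, and only boundedly many points are used. So, up to $o(1)$ in total variation, each arrival point is a fresh uniform sample from its class. With probability $1-o(1)$, the pieces are therefore mapped injectively and disjointly.

Whatever the cell, the $\ip S$-name of such a sample is asymptotically Haar distributed, conditioned on the prescribed value of $\kappa'_s$. This is the Markov rule defining $m_{X_{S'}}$, so the expected distribution of names converges. Exploring from two independent points gives asymptotically independent patterns, so the variances tend to zero.
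\end{proof}

We construct two $E$-models. The first has almost no solutions besides the planted one.

\begin{lem}\label{L:rigid}
Let $n_i\to\infty$ be multiples of $|A|$. There is an $E$-model $(Z^0_i,\omega_i)$ with $|Z_i^0|=n_i$ and the following property. For each $\eps>0$ there is $\delta>0$ such that, for large $i$, every labeling which violates each constraint at no more than $\delta n_i$ points agrees outside $\eps n_i$ points with $\Phi\circ\omega_i$, for some $\Phi\colon A\to A$.
\end{lem}

\begin{proof}
Drop the index $i$. Take an equidistributed labeling $\omega$ of a set of size $n$, and choose the permutations as in Lemma \ref{L:extend}, with $S=\emptyset$, $S'=E$ and one cell. By a diagonal argument, it suffices to show that for each $\eps$ the property holds with probability tending to one.

Regard labelings as random variables on $Z^0$. For a labeling $\omega'$, define in terms of conditional Shannon entropy
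\[h_e=\max\{H(\kappa_e\omega'\mid\kappa_e\omega),\,H(\kappa'_e\omega'\mid\kappa'_e\omega)\},\qquad h=\sum_{e\in E}h_e.\]
An element of $A_w$ is determined by any two of its three coordinates. An element of $A_\ell$ is determined by any $k$ of its $q$ values. Using subadditivity and averaging over these choices,
\[H(\omega'\mid\omega)\le\sum_vH(\omega'_v\mid\omega_v)\le\Big(\frac23+\frac kq\Big)h=(1-\gamma)h,\]
where $\gamma>0$ because $3k<q$. The joint distribution of $(\omega,\omega')$ determines $h$. There are $n^{O(1)}$ possible joint distributions, and each is realized by at most $e^{(1-\gamma)hn}$ labelings $\omega'$.

Fix $\omega'$ and $e$. The function $z\mapsto\kappa_e'\omega'(ze)$ is uniformly distributed on a set of size at least $n^{-O(1)}\exp(nH(\kappa'_e\omega'\mid\kappa'_e\omega))$. For the constraint to fail at no more than $\delta n$ points, this function must lie in a given Hamming ball. That ball has size at most $e^{\eta n}$, where $\eta\to0$ as $\delta\to0$. Applying the same argument to $e^{-1}$, we see that the probability of this event is at most $n^{O(1)}e^{-(h_e-\eta)n}$.

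The permutations are independent. So the expected number of labelings with $h\ge\eps$ which nearly satisfy all the constraints is at most
\[n^{O(1)}\exp\big(-(\gamma\eps-|E|\eta)n\big).\]
This tends to zero if $\delta$ is small. If instead $h<\eps$, then $H(\omega'\mid\omega)<\eps$. Let $\Phi(\alpha)$ be the most frequent value of $\omega'$ on $\{\omega=\alpha\}$. Any probability vector $(p_j)$ satisfies $1-\max_jp_j\le H((p_j))$, so $\omega'=\Phi\circ\omega$ outside $\eps n$ points.
\end{proof}

The second model has many solutions.

\begin{lem}\label{L:rich}
There is an $E$-model $(Z_i^1,\omega_i)$ such that $|Z^1_i|$ is a power of $q$ and $Z_i^1$ has at least $q^{q|Z_i^1|/2}$ exact labelings.
\end{lem}

\begin{proof}
\emph{Part 1: an action of $\ip{E_{12}}$.}
For $f\in\F_q[T]$ let
\[u_1(f)=\begin{pmatrix}1&f\\0&1\end{pmatrix},\qquad u_2(f)=\begin{pmatrix}1&0\\Tf&1\end{pmatrix}.\]
The groups $u_1(\F_q[T])$ and $u_2(\F_q[T])$ generate their free product. This follows by ping-pong on the nonzero rows $(f_1,f_2)$, divided according to whether $\deg f_1>\deg f_2$.

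Let $U_1=u_1(\F_q)$ and $U_2=u_2(\F_q)$. Number the vertices of our graph by positive integers, and for the $j$-th vertex $v$ put
\[\mu_v=u_1(T^{3j})\,u_2(T^{3j+1})\,u_1(T^{3j+2}).\]
The middle letters never cancel in a reduced word in $U_1$, $U_2$ and the $\mu_v$. So these generate the free product of $U_1$, $U_2$ and the free group on the $\mu_v$.

For $w=(a,b)$ put $u(w,1)=u_1(a)$ and $u(w,2)=u_2(b^r)$. Define a homomorphism $\iota\colon\ip{E_{12}}\to SL_2(\F_q[T])$ by
\[\iota(e)=\mu_w\,u(e)^{-1}\mu_\ell^{-1}\qquad\text{for $e$ joining $w$ to $\ell$}.\]
We claim that $\iota$ is injective. Split a nonempty reduced word into maximal subwords which spell paths in the graph. A path from $v$ to $v'$ is sent to $\mu_vu\mu_{v'}^{-1}$ with $u\in U_1*U_2$. Each passage through a line contributes a nontrivial letter to $u$, and successive lines on the path alternate between types $1$ and $2$. A closed non-backtracking path passes through a line, so $u\ne1$ if $v=v'$. By maximality, the letters $\mu$ do not cancel between consecutive subwords. This proves the claim.

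Let $\ip{E_{12}}$ act through $\iota$ on $W_i=(\F_q[T]/T^i)^2$. A matrix other than the identity fixes a proportion $O(q^{-i})$ of $W_i$, so these actions are asymptotically free. In the monomial basis $W_i=\F_q^{2i}$, and the maps $u_1,u_2$ on $\F_q$ have the form required by Theorem \ref{T:code}.

For $f\in\mathcal C$ define a labeling $\alpha^f$ of $W_i$ as follows. With $w=(a,b)$, let
\begin{align*}
\alpha^f_w(z)&=\big(f(a,b,z\mu_w),\,-f(a,b,z\mu_w),\,0\big),\\
\alpha^f_\ell(z)&=\big[x\mapsto f(x,b,z\mu_\ell u_1(x))\big]&&\text{for }\ell=(1,b),\\
\alpha^f_\ell(z)&=\big[y\mapsto-f(a,y,z\mu_\ell u_2(y^r))\big]&&\text{for }\ell=(2,a),
\end{align*}
and let $\alpha^f_\ell=0$ for lines of type $3$. Since $\iota(e)\mu_\ell u(e)=\mu_w$, the labeling $\alpha^f$ is exact for $E_{12}$. Also $\kappa_e\alpha^f=\kappa'_e\alpha^f=0$ for $e\in E_3$. By Theorem \ref{T:code}, there are at least $q^{q|W_i|/2}$ such labelings.

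\emph{Part 2: the model.}
In an exact labeling for $E_{12}$, the line components may be chosen freely, and they determine the point components by a local rule. The same rule parametrizes $X_{E_{12}}$.

Let $\Omega_i$ be the space of all exact labelings of $W_i$. Put $Z_i^1=W_i\times\Omega_i$, with trivial action on $\Omega_i$, and let $\omega_i(z,\alpha)=\alpha(z)$. At a fixed $z$, the line components of the name are independent and uniform on any ball which embeds at $z$. So this is an $E_{12}$-model. For $e\in E_3$, both $\kappa_e\omega_i$ and $\kappa'_e\omega_i$ are exactly uniform. Lemma \ref{L:extend}, with one cell, therefore extends it to an $E$-model.

Finally, choose a labeling $\alpha^f$ separately on each copy of $W_i$. The result is exact for all of $E$, regardless of how $E_3$ acts.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:luck}]
Take $H=\ip E$. The exact labelings form the kernel of a fixed matrix over $\F_p[H]$, and the associated group shift is $X_E$. Use the pseudometric $\rho(x,x')=1_{x(1)\ne x'(1)}$. By Lemma \ref{L:rigid}, all sufficiently good microstates on $Z^0_i$ lie in $|A|^{|A|}$ Hamming balls of arbitrarily small relative radius. So the entropy is zero and the kernel has size $e^{o(n_i)}$. By Lemma \ref{L:rich}, the kernel on $Z_i^1$ is exponentially large. It then contains an exponentially large separated set, so the entropy is positive.
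\end{proof}

We now link the two models. Discarding finitely many terms, we may assume that $|A|$ divides $|Z_i^1|$. Apply Lemma \ref{L:rigid} with $n_i=(|A|-1)|Z^1_i|$. Let $Z_i=Z^0_i\sqcup Z_i^1$, with the combined labeling $\omega_i$. This is an $E$-model.

Define $c_i\colon Z_i\to A$ as follows. On $Z_i^1$ let $c_i=\omega_i$. On $Z_i^0$ choose the values $c_i(z)$ independently and uniformly from $A\setminus\{\omega_i(z)\}$. Given any pattern in the name, each value of $c_i$ has limiting frequency $1/|A|$. Indeed, this is both the proportion of $Z_i^1$ in $Z_i$ and the number $(1-1/|A|)/(|A|-1)$. So we may fix $c_i$ for which the joint distribution of the name and $c_i$ tends to the product of $m_{X_E}$ with the uniform measure on $A$.

Apply Lemma \ref{L:extend} with the cells $Q_\beta=c_i^{-1}(\beta)$, $\beta\in A$, to define the action of $t$. We obtain an $(E\cup\{t\})$-model in which each $Q_\beta$ is $t$-invariant, and
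\begin{equation}\label{E:cells}
\omega_i\ne\beta\text{ on }Q_\beta\cap Z_i^0,\qquad Q_\beta\cap Z_i^1=\{z\in Z_i^1:\omega_i(z)=\beta\},\qquad\frac{|Q_\beta\cap Z_i^1|}{|Q_\beta|}\to\frac1{|A|}.
\end{equation}

Let $G$ be a countable nonabelian free group. Embed $\Gamma$ in $G$ as a malnormal subgroup. This is possible because a generic finite tuple in a nonabelian free group of finite rank freely generates a malnormal subgroup \cite{Jit}. If the rank of $G$ is at least $3q^2+1$, take $\Gamma$ to be generated by part of a basis of $G$. Put
\[X=\{x\in A^G:\kappa_s(x(g))=\kappa'_s(x(gs))\text{ for all }g\in G,\ s\in E\cup\{t\}\}.\]
This is a group shift of finite type. Under $m_X$, the restrictions to the cosets $g\Gamma$ are independent copies of $X_\Gamma$. Together with the independence of distant subtrees in $\Gamma$, this shows that $G\actson(X,m_X)$ is mixing. As $G$ is torsion-free and $X$ is nontrivial, the action is essentially free.

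\begin{lem}\label{L:transfer}
There are finite $G$-sets $Z_i'$, forming a sofic approximation for which $m_X$ is sofic, such that $Z_i'$ contains the $\Gamma$-set $Z_i$ and $|Z'_i|/|Z_i|$ is constant. If $\Gamma$ is generated by part of a basis of $G$, then $Z_i'=Z_i$.
\end{lem}

\begin{proof}
By malnormality, $\Gamma$ permutes the cosets $g\Gamma\ne\Gamma$ freely. So as a $\Gamma$-space, $X$ is the product of $X_\Gamma$ with a Bernoulli shift, possibly trivial. Supplement $\omega_i$ by independent random labels from the base of this Bernoulli shift and take names. By asymptotic freeness and a second moment estimate, we obtain maps $\phi_i\colon Z_i\to X$ whose distributions tend to $m_X$, with $\phi_i(zg)=g^{-1}\phi_i(z)$ for $g\in\Gamma$. Extend $\phi_i$ by the same formula to the induced $G$-set $Z_i\times_\Gamma G$. On each slice $Z_ig$, its distribution tends to $m_X$.

Write the generators of $\Gamma$ as reduced words in a basis of $G$. Let $Z_i'$ be the union of the slices $Z_ig$, where $g$ runs over all prefixes of these words, including $1$. A basis element $s$ of $G$ maps some slices of $Z_i'$ onto slices of $Z_i'$. Keep its action on those, and pair the remaining source slices with the remaining target slices. The distributions of $s^{-1}\phi_i$ on a source slice and of $\phi_i$ on a target slice both tend to $m_X$. So we can define $s$ between paired slices by bijections for which the mean distance from $\phi_i(zs)$ to $s^{-1}\phi_i(z)$ tends to zero.

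This defines an action of $G$ on $Z_i'$, under which $\Gamma$ acts on $Z_i$ as before. The joint distribution of $(\phi_i(z),\phi_i(zg))$ tends to the law of $(x,g^{-1}x)$ for every $g\in G$. If $g\ne1$, this law gives the diagonal measure zero. So the actions are asymptotically free, and $(\phi_i)$ is a Haar sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:negative}]
Use the approximation $Z_i'$, with $d_i=|Z_i'|$, and the pseudometric $\rho(x,x')=1_{x(1)\ne x'(1)}$. A microstate $\psi$ has the labeling $z\mapsto\psi(z)(1)$, and $\rho_2^2$ is the normalized Hamming distance between labelings. We know that $m_X$ is sofic, so $0\le h_{m_X}(X)\le\htop(X)\le\log|A|$.

Call a labeling of $Z_i$ \emph{special} if it is a function of $\omega_i$ on each of $Z_i^0$ and $Z_i^1$. There are at most $|A|^{2|A|}$ special labelings.

\emph{Part 1: for every $\eps>0$ there are $F,L,\delta$ such that, for large $i$, the labeling of each $\psi\in\Map_{m_X}(F,L,\delta,\sigma_i)$ agrees on $Z_i$ with a special labeling outside $\eps d_i$ points.}

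If not, there is a Haar sequence along a subsequence whose labelings $\omega'_i$ stay away from all special labelings. These violate each constraint at $o(d_i)$ points. By Lemma \ref{L:rigid}, after passing to a further subsequence, there is $\Phi\colon A\to A$ such that $\omega_i'=\Phi\circ\omega_i$ on $Z_i^0$ outside $o(d_i)$ points.

Fix $\beta\in A$, and choose $\beta'\in A$ outside $\Phi(A\setminus\{\beta\})$. Under $m_X$ the coordinates $x(t^j)$ are independent and uniform. So for every $J$,
\[\limsup_{i\to\infty}\frac1{d_i}\sum_{z\in Z_i'}\Big|\frac1J\sum_{j=1}^J1_{\omega'_i(zt^j)=\beta'}-\frac1{|A|}\Big|^2\le\frac1J.\]
The cell $Q_\beta$ is $t$-invariant and has size proportional to $d_i$. Averaging over it and letting $J\to\infty$, we see that $\omega_i'$ takes the value $\beta'$ on a proportion $1/|A|+o(1)$ of $Q_\beta$.

By \eqref{E:cells} and the choice of $\beta'$, only $o(d_i)$ of these points lie in $Z_i^0$. The remaining part of $Q_\beta$ has proportion $1/|A|+o(1)$, again by \eqref{E:cells}. Hence $\omega'_i=\beta'$ on all but $o(d_i)$ points of $\{z\in Z^1_i:\omega_i(z)=\beta\}$. As $\beta$ was arbitrary, $\omega_i'$ is within $o(d_i)$ of a special labeling, a contradiction.

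If $Z_i'=Z_i$, Part 1 shows at once that $h_{m_X}(X)=0$.

\emph{Part 2: $\htop(X)>h_{m_X}(X)$.}

Let $\vartheta=|Z_i^1|/d_i$, a positive constant. Extend the exact labelings from Lemma \ref{L:rich} by zero to $Z_i'$. They remain exact, because $Z_i^1$ is $\ip E$-invariant and $t$ imposes no constraint. Their $G$-names give at least $e^{\vartheta d_i}$ exactly equivariant maps $Z_i'\to X$. For all small $\eps>0$, we can select from these a family $\mathcal E$ of size at least $e^{\vartheta d_i/2}$ whose labelings differ pairwise at more than $\eps d_i$ points.

Let $F,L,\delta$ be at least as fine as Part 1 requires for $\eps/4$. Let $\Omega\subseteq\Map_{m_X}(F,L,\delta,\sigma_i)$ have labelings which differ pairwise at more than $\eps d_i$ points. There is a subfamily $\Omega'$, of size at least $|A|^{-2|A|}|\Omega|$, whose labelings are all within $\eps d_i/4$ of the same special labeling on $Z_i$. Two distinct members of $\Omega'$ then differ at more than $\eps d_i/2$ points outside $Z_i$.

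The sums $\psi+\psi'$, with $\psi\in\Omega'$ and $\psi'\in\mathcal E$, lie in $\Map(F,\delta,\sigma_i)$. The labelings of the members of $\mathcal E$ vanish outside $Z_i$, so the labelings of these sums differ pairwise at more than $\eps d_i/2$ points. Letting $i\to\infty$, refining $F,L,\delta$, and letting $\eps\to0$, we obtain
\[\htop(X)\ge h_{m_X}(X)+\vartheta/2.\qedhere\]
\end{proof}

\end{document}
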